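\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathcal E}
\newcommand{\KK}{\mathcal K}

\begin{document}

\title{Self-Affine Measures of Determinant Near One and a Problem of D. H. Lehmer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the smoothness of homogeneous self-affine measures in $\R^d$, uniformly in $d$, with Lehmer's problem on Mahler measures. Lehmer's conjecture implies that every irreducible such measure whose linear part $A$ satisfies $|\det A|\ge 1-c$ has a convolution power with continuous density, where $c>0$ is independent of $d$. It also implies that the measure itself has a continuous density when $|\det A|\ge 1-c'/\log^2(2d)$, where $c'$ depends only on the least digit probability. No matrices are excluded. Conversely, the first conclusion implies Lehmer's conjecture for polynomials with no roots on the unit circle.
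\end{abstract}

\maketitle

\section{Introduction}

In 1940, Erd\H os \cite{Er2} showed that the law of the random series $\sum\pm\lambda^n$ is absolutely continuous for almost every $\lambda$ close to $1$. A year earlier he had found that it is singular when $1/\lambda\in(1,2)$ is a Pisot number \cite{Er1}. It is a long-standing problem to decide whether there are any exceptions close to $1$; see \cite{PSS} for its history. The same problem arises when $\lambda$ is replaced by a contracting $d\times d$ matrix, and one may then also ask how the meaning of `close to $1$' depends on $d$.

Let $A\in GL_d(\R)$ have spectral radius less than $1$, and put
\begin{equation*}
h(A)=-\log|\det A|.
\end{equation*}
Let $a_0,\dots,a_m\in\R^d$, and let $Z_0,Z_1,\dots$ be independent random vectors equal to $a_j$ with probability $p_j$, where $\sum p_j=1$ and $w=\min p_j>0$. The law $\nu$ of
\begin{equation*}
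\sum_{n\ge0}A^nZ_n
\end{equation*}
is called a \textit{homogeneous self-affine measure}. We call it \textit{irreducible} if the vectors $A^n(a_j-a_0)$, $n\ge0$, span $\R^d$. This says only that $\nu$ is not carried by an affine hyperplane. We write $\widehat\nu(\xi)=\int e^{2\pi i\langle\xi,x\rangle}d\nu(x)$.

The Mahler measure of a polynomial $Q=q\prod(X-\alpha_i)$ is $M(Q)=|q|\prod\max(1,|\alpha_i|)$. Lehmer's conjecture \cite{Le} asserts that the following holds for some $0<\kappa\le 1/10$:
\begin{equation}
\label{lehmer}
Q\in\Z[X]\setminus\{0\},\quad \log M(Q)\le\kappa\quad\Longrightarrow\quad M(Q)=1.
\end{equation}
We prove that this rules out all exceptions, under a condition on the determinant alone.

\begin{theorem}
\label{main}
Assume (\ref{lehmer}). There is a constant $C$, depending only on $\kappa$, such that the following hold for every $d\ge1$ and every irreducible homogeneous self-affine measure $\nu$ on $\R^d$.

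(i) If $h(A)\le\kappa/20$, then $\widehat\nu\in L^p(\R^d)$ for $p=Cw^{-2}\log(2d)$. In particular $\nu^{*n}$ has a continuous density for all $n\ge p$.

(ii) If $h(A)\le w^2/(C\log^2(2d))$, then $\widehat\nu\in L^1(\R^d)$, and so $\nu$ has a continuous density.
\end{theorem}

The eigenvalues of $A$ may be real or complex, algebraic or transcendental, and their distances from the unit circle may have completely different orders of magnitude. Jordan blocks are allowed.

Theorem \ref{main} is conditional, and we do not prove its conclusions outright. The next statement shows that doing so would require progress on Lehmer's problem. It is a routine extension of the argument of \cite{Er1}; compare \cite{Ra}.

\begin{prop}
\label{converse}
Let $Q$ be the minimal polynomial of an algebraic unit. Suppose that $Q$ has no roots on the unit circle and $d$ roots inside it. Then there is an irreducible homogeneous self-affine measure $\nu$ on $\R^d$, with two equally likely digits and $h(A)=\log M(Q)$, such that $\widehat\nu$ does not tend to zero at infinity.
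\end{prop}

\subsection{Relation to Lehmer's problem and to earlier work}

Consider the assertion
\begin{itemize}
\item[(S)] There is $c>0$ such that, in every dimension, every irreducible homogeneous self-affine measure with $h(A)\le c$ has an absolutely continuous convolution power.
\end{itemize}
By Theorem \ref{main}, Lehmer's conjecture implies (S). A nonzero algebraic number which is not a unit has Mahler measure at least $2$. Proposition \ref{converse} and the Riemann--Lebesgue lemma therefore show that (S) implies Lehmer's conjecture for all polynomials without roots on the unit circle. In the same way, the conclusion of part (ii) would give $\log M(Q)\gg(\log n)^{-2}$ for irreducible $Q$ of degree $n\ge2$ without such roots. This is stronger than Dobrowolski's bound $\log M(Q)\gg(\log\log n/\log n)^3$ \cite{Do}, which to our knowledge has not been improved in order of magnitude for this class.

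Part (i) may also be read without any hypothesis, by taking $\kappa=20h(A)$. If $\nu$ is irreducible, $h(A)\le1/200$, and $\widehat\nu$ lies in no $L^p$ with $p<\infty$, then some $Q\in\Z[X]$ satisfies $1<M(Q)\le|\det A|^{-20}$.

The closest earlier result is that of Breuillard and Varj\'u \cite{BV1,BV2}. It concerns $d=1$, and says that Lehmer's conjecture implies that Bernoulli convolutions have dimension $1$ for all $\lambda$ near $1$. Their proof uses entropy, and does not give absolute continuity.

The published theorems that establish absolute continuity of homogeneous measures are mainly of two kinds. Those of the first kind discard a set of parameters. These include the results of Solomyak \cite{So1} and Shmerkin \cite{Sh} on the line, Shmerkin and Solomyak \cite{SS} in the plane, and Solomyak \cite{So2,So3} for diagonal matrices and similarities in higher dimensions. Those of the second kind treat algebraic parameters, as in Varj\'u \cite{Va}, Kittle and Kogler \cite{KK1,KK2}, and the recent preprint \cite{Alg}. The preprint \cite{OAI} gives a criterion for singularity of Bernoulli convolutions in the form of an infinite approximation condition, and proves singularity for quartic Salem numbers. Lindenstrauss and Varj\'u \cite{LV} obtain all contraction ratios near $1$ when $d\ge3$, but they need non-commuting rotations with a spectral gap.

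Theorem \ref{main} also bears on the support of $\nu$. Hare and Sidorov \cite{HS} showed that in the irreducible two-digit case the support has nonempty interior when $h(A)\le(\log2)/d$. Under (\ref{lehmer}), part (ii) replaces $1/d$ here by a constant multiple of $1/\log^2(2d)$.

\section{Proof of Theorem \ref{main} for convolution powers}

We assume (\ref{lehmer}) in this section and the next. The size of $\widehat\nu(\xi)$ is controlled by how close certain linear recurrence sequences stay to the integers. We shall show that such a sequence, once it has left the neighbourhood of zero, is repelled from the integers on every later time scale. We then use this to count the frequencies at which $\widehat\nu$ is large. The counting is in the tradition of the Erd\H os--Kahane argument \cite{Er2,Ka}, but here the matrix is fixed and no parameters are discarded.

Write $\|t\|$ for the distance from $t$ to $\Z$. For a real sequence $x=(x_n)_{n\in\Z}$ and an interval $I$, define
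\begin{equation*}
\EE(x;I)=\sum_{n\in I\cap\Z}\|x_n\|^2,\qquad \EE(x)=\sum_{n\le0}\|x_n\|^2.
\end{equation*}
A polynomial $\sum c_iX^i$ \textit{annihilates} $x$ if $\sum c_ix_{n+i}=0$ for all $n$. If $\prod(X-\theta_i)$ annihilates $x$, then $\prod(X-\theta_i^q)$ annihilates every subsequence $(x_{a+qn})_n$.

Let $P$ be a monic real polynomial of degree $d$ such that
\begin{equation}
\label{Pcond}
\text{all roots of $P$ have modulus greater than $1$, and }\log M(P)\le\kappa/20.
\end{equation}
Let $V(P)$ be the space of real sequences on $\Z$ annihilated by $P$. Its elements decay exponentially as $n\to-\infty$. Put
\begin{equation*}
b=C_1d,\qquad K=b^{26},
\end{equation*}
where $C_1\ge2000$ is an integer, depending only on $\kappa$, so large that
\begin{equation}
\label{blarge}
9d^2\log(3n)\le\kappa n/5\qquad\text{for all }d\ge1\text{ and }n\ge b^3.
\end{equation}

\begin{prop}
\label{gap}
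Let $y\in V(P)$ satisfy $|y_n|\le1/4$ for all $n<0$, and $|y_0|\ge1/16$. Then for every integer $G\ge1$ we have
\begin{equation*}
\EE(y;[G,KG))>1/100.
\end{equation*}
\end{prop}

For $x\in V(P)$, define the \textit{rounding} of $x$ to be the integer sequence $k(x)=(\lfloor4x_n+1/2\rfloor)_{n\le0}$. Let $\KK(P)$ be the set of all roundings, and for $k\in\KK(P)$ let $\EE_*(k)$ be the infimum of $\EE(x)$ over all $x$ with $k(x)=k$.

\begin{prop}
\label{count}
There is a constant $C_2$, depending only on $\kappa$, such that with $t=C_2\log(2d)$ we have
\begin{equation*}
\sum_{k\in\KK(P)}e^{-t\EE_*(k)}\le6.
\end{equation*}
\end{prop}

Let us deduce part (i) of Theorem \ref{main}. Take $P$ to be the characteristic polynomial of $A^{-1}$, so that $\log M(P)=h(A)$ and (\ref{Pcond}) holds. For $\xi\in\R^d$ and $1\le j\le m$, define $x^j(\xi)\in V(P)$ by
\begin{equation*}
x^j(\xi)_n=\langle\xi,A^{-n}(a_j-a_0)\rangle.
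\end{equation*}
Since $1-\cos2\pi s\ge8\|s\|^2$, for real $s_0,\dots,s_m$ we have
\begin{equation*}
\Big|\sum_jp_je^{2\pi is_j}\Big|^2\le1-16w^2\sum_{j\ge1}\|s_j-s_0\|^2.
\end{equation*}
Applying this to each factor of $\widehat\nu(\xi)=\prod_{n\ge0}\sum_jp_je^{2\pi i\langle\xi,A^na_j\rangle}$ gives
\begin{equation}
\label{fourier}
|\widehat\nu(\xi)|\le\exp\Big(-8w^2\sum_{j=1}^m\EE(x^j(\xi))\Big).
\end{equation}
Partition $\R^d$ according to the tuple $(k(x^j(\xi)))_j$. Each cell lies in a translate of
\begin{equation*}
\Omega=\{\xi\:|\:|x^j(\xi)_n|\le1/4\text{ for all $j$ and all }n\le0\},
\end{equation*}
which is bounded because $\nu$ is irreducible. If $8w^2p\ge t$, then (\ref{fourier}) and Proposition \ref{count} give $\int|\widehat\nu|^p\le6^m\operatorname{vol}(\Omega)<\infty$. The statement about $\nu^{*n}$ follows by Fourier inversion.

\subsection{Recurrence sequences close to the integers}

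Our first lemma is the only place where (\ref{lehmer}) is used. Its first half is the Hankel determinant method of Kronecker, Pisot and Salem \cite{Sa}, applied on a finite range. Its second half plays integrality off against Jensen's formula.

Let $(u_n)_{n\ge0}$ be a real sequence annihilated by a polynomial of degree $d$. Let $W(n)$ be the largest Euclidean norm of an exterior product of rows of the matrix $(u_{i+j})_{0\le i,j<n}$. The empty product is included, so that $W(n)\ge1$.

\begin{lemma}
\label{hankel}
Let $L$ and $N$ be integers with $1\le L\le N/2$. Suppose that $\sum_{0\le n<2N}\|u_n\|^2\le1/100$, and that
\begin{equation*}
10^dW(n)<5^n\quad(L\le n\le N),\qquad 10^dW(N)\le e^{\kappa N/2}.
\end{equation*}
Let $k_n$ be the integer nearest to $u_n$. Then there is a monic $Q=\sum q_iX^i\in\Z[X]$ of degree $D<L$, with $M(Q)=1$, such that $\sum_iq_ik_{n+i}=0$ for $0\le n<N$.
\end{lemma}

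\begin{proof}
Let $r\le n\le N$. Each row of $(k_{i+j})_{0\le i<r,\,0\le j<n}$ differs from the corresponding row of $(u_{i+j})$ by a vector of norm at most $1/10$. The latter matrix has rank at most $d$. Expanding by multilinearity, we see that the volume spanned by the $r$ integer rows is at most
\begin{equation}
\label{volume}
2^r10^{d-r}W(n)=10^d5^{-r}W(n).
\end{equation}
Taking $r=n$ shows that the integer $H_n=\det(k_{i+j})_{0\le i,j<n}$ vanishes for $L\le n\le N$. Put $H_0=1$, and let $D<L$ be the largest index at most $N$ with $H_D\ne0$.

Define a linear form on polynomials by $\ell(X^n)=k_n$. As $H_D\ne0$, there is a primitive $Q\in\Z[X]$ of degree exactly $D$, with positive leading coefficient, such that $\ell(X^nQ)=0$ for $0\le n<D$. We claim that this holds for all $n<N$. If not, let $s\in[D,N)$ be the first failure. Consider the bilinear form $\ell(fg)$ on polynomials of degree at most $s$, in the basis
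\begin{equation*}
1,X,\dots,X^{D-1},\qquad Q,XQ,\dots,X^{s-D}Q.
\end{equation*}
The two groups are orthogonal, and the first block has determinant $H_D$. In the second block, $\ell(X^{i+j}Q^2)$ is zero for $i+j<s-D$ and nonzero for $i+j=s-D$. Hence $H_{s+1}\ne0$, contrary to the choice of $D$.

It remains to bound $M(Q)$, and we may assume that $D\ge1$. Identify $\Z^N$ with the integer polynomials of degree less than $N$. By Gauss's lemma, the polynomials $X^jQ$ with $0\le j<N-D$ span a primitive sublattice $\Gamma$. For any monic real polynomial $R$, Jensen's formula and the concavity of the logarithm give
\begin{equation*}
\Big(\int_0^1|RQ(e^{2\pi is})|^2ds\Big)^{1/2}\ge\exp\int_0^1\log|RQ(e^{2\pi is})|\,ds=M(R)M(Q)\ge M(Q).
\end{equation*}
Every Gram--Schmidt length of the basis $X^jQ$ is therefore at least $M(Q)$, and the covolume of $\Gamma$ is at least $M(Q)^{N-D}$.

A primitive sublattice of $\Z^N$ has the same covolume as its orthogonal lattice $\Gamma^\perp\cap\Z^N$. The latter has rank $D$, and contains the $D$ independent vectors $(k_{i+j})_{0\le j<N}$, $0\le i<D$. By (\ref{volume}),
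\begin{equation*}
M(Q)^{N/2}\le M(Q)^{N-D}\le10^dW(N)\le e^{\kappa N/2}.
\end{equation*}
Now (\ref{lehmer}) gives $M(Q)=1$, and in particular $Q$ is monic.
\end{proof}

To estimate $W(n)$ we use Newton's interpolation formula. If $F=\prod_{s=1}^r(X-\theta_s)$ and $F_l=\prod_{s\le l}(X-\theta_s)$, it states that
\begin{equation}
\label{newton}
X^i\equiv\sum_{l=0}^{r-1}c_{i,l}F_l\pmod F,
\end{equation}
where $c_{i,l}$ is the sum of the $\binom il$ monomials of degree $i-l$ in $\theta_1,\dots,\theta_{l+1}$.

\begin{lemma}
\label{minors}
Let $y\in V(P)$ satisfy $|y_i|\le1$ for $i<0$, and let $n\ge\max(9,d)$. Then every minor of the matrix $(y_{i+j-2d})_{0\le i,j\le n}$ has absolute value at most $n^{7d^2}M(P)^{2n}$.
\end{lemma}

\begin{proof}
Apply (\ref{newton}) to $F=P$, with the roots listed in order of increasing modulus. Then $|c_{i,l}|\le n^d|\theta_{l+1}|^n$ for $i\le n$, so every minor of the matrix $U=(c_{i,l})$ is at most $d!\,n^{d^2}M(P)^n$ in absolute value.

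Put $\ell(X^i)=y_{i-2d}$. This form vanishes on multiples of $P$, so our matrix equals $UHU^T$, where $H=(\ell(F_lF_{l'}))_{0\le l,l'<d}$. All roots have modulus at most $2$, and $\deg F_lF_{l'}<2d$. Hence the entries of $H$ are at most $9^d$, and its minors at most $d!\,9^{d^2}$. The Cauchy--Binet formula gives the bound $4^d(d!)^39^{d^2}n^{2d^2}M(P)^{2n}$, which suffices.
\end{proof}

We also need to know that once a recurrence sequence has started to grow, it continues to grow at a comparable exponential rate. The following form of this principle does not involve the roots at all.

\begin{lemma}
\label{convex}
Let $y\in V(P)$ satisfy $|y_i|\le1$ for $i<0$, and put $S(n)=\log\max(1,\sup_{i\le n}|y_i|)$. For all integers $1\le n\le T$ we have
\begin{equation*}
S(n)\le6d^2\frac nTS(T)+d^2\frac Tn.
\end{equation*}
\end{lemma}

\begin{proof}
This is trivial if $T<3dn$. Otherwise let $\lambda=\lfloor T/(3dn)\rfloor\ge T/(6dn)$. It is enough to show that
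\begin{equation}
\label{convex2}
S(n)\le\frac d\lambda S(3\lambda dn)+\lambda d^3,
\end{equation}
and we may assume that $S(n)>\lambda d^3$. Choose $0\le a\le n$ with $|y_a|=e^{S(n)}$, and put $z_j=y_{a+(n+1)j}$. Call $j$ a \textit{$\sigma$-peak} if $z_j\ne0$ and $|z_{j-i}|\le|z_j|e^{-\sigma i}$ for $1\le i\le d$. Since $|z_j|\le1$ for $j<0$, the index $0$ is an $(S(n)/d)$-peak.

Suppose that $j$ is a $\sigma$-peak. Put $\sigma'=\sigma-d^2$ and $\omega_i=z_{j+i}e^{-\sigma'i}/z_j$. The matrix $(\omega_{i+i'-d})_{0\le i,i'\le d}$ is singular, because $z$ satisfies a recurrence of order $d$. Its antidiagonal entries equal $1$, and the entries above the antidiagonal have absolute value at most $e^{-d^2}\le1/(d+1)!$. Every term of its determinant other than the antidiagonal one contains such a small entry. It follows that $|\omega_i|>1$ for some $1\le i\le d$.

Choose $i$ to maximise $|\omega_i|$ over $-d\le i\le d$. Then $1\le i\le d$, the index $j+i$ is a $\sigma'$-peak, and $|z_{j+i}|\ge|z_j|e^{\sigma'i}$.

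Repeat this step $\lambda$ times, starting from $0$. All the slopes that occur are at least $S(n)/d-\lambda d^2>0$. We obtain $j\le\lambda d$ with $\log|z_j|\ge\lambda(S(n)/d-\lambda d^2)$. As $a+(n+1)j\le3\lambda dn$, this proves (\ref{convex2}).
\end{proof}

\subsection{Proof of Proposition \ref{gap}}

For the powers of a fixed algebraic number, statements of this type go back to Bufetov and Solomyak \cite{BS} and Varj\'u and Yu \cite{VY}. There the integer recurrence is supplied by the minimal polynomial. Here it will be supplied by Lemma \ref{hankel}.

The interval $[G,KG)$ contains $[b^3G,b^3G+2b^{25}G)$. After renaming $b^3G$ as $G$, it is therefore enough to derive a contradiction from
\begin{equation}
\label{quiet}
G\ge b^3,\qquad N=b^{22}G,\qquad\EE(y;[G,G+2N))\le1/100.
\end{equation}
Define $S(n)$ as in Lemma \ref{convex}, and write $S=S(3G)$.

\medskip
\textit{Step 1: an integer recurrence.} We apply Lemma \ref{hankel} to $u_n=y_{G+n}$. Suppose first that $n\ge G$. Then $(u_{i+j})_{0\le i,j<n}$ is a submatrix of the matrix in Lemma \ref{minors}, taken with $3n$ in place of $n$. An exterior product of at most $d$ rows has at most $n^d$ coordinates, and each is a minor. By (\ref{Pcond}) and (\ref{blarge}),
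\begin{equation*}
10^dW(n)\le(3n)^{9d^2}M(P)^{6n}\le e^{\kappa n/2}<5^n.
\end{equation*}
If instead $n\le G$, all entries are at most $e^S$, so $W(n)\le(\sqrt n\,e^S)^d$. This gives $10^dW(n)<5^n$ as soon as $n\ge d(S+10d)$.

We may therefore take $L=\min(G,\lceil d(S+10d)\rceil)$. We obtain a monic $Q\in\Z[X]$ with $M(Q)=1$, whose degree satisfies
\begin{equation}
\label{degree}
D<G,\qquad D\le d(S+10d).
\end{equation}
We also obtain an integer sequence $(k_n)_{n\ge0}$ annihilated by $Q$, such that $k_n$ is the integer nearest to $y_{G+n}$ for $0\le n<N$. Beyond this range we define $k_n$ by the recurrence.

\medskip
\textit{Step 2: its order is bounded in terms of $d$.} We claim that
\begin{equation}
\label{slow}
S(b^4G)\le S+2+5D\log b.
\end{equation}
If $D=0$ then $k=0$, and this is clear. Otherwise put $q=\lfloor G/D\rfloor\ge G/(2D)$. For $0\le a<q$, the sequence $(k_{a+qi})_{i\ge0}$ is annihilated by a monic polynomial of degree $D$ with all roots in the closed unit disc. Its first $D$ terms have absolute value at most $2e^S$. If $a+qi\le b^4G$ then $i\le2b^4D$, and (\ref{newton}) gives
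\begin{equation*}
|k_{a+qi}|\le2e^S\sum_{l<D}2^l\binom il\le2e^S(4eb^4)^D\le2e^Sb^{5D}.
\end{equation*}
This proves (\ref{slow}).

By (\ref{degree}), the right hand side of (\ref{slow}) is at most $6d(S+10d)\log b$. Lemma \ref{convex} with $n=3G$ and $T=b^4G$ now yields
\begin{equation*}
S\le\frac{108d^3\log b}{b^4}(S+10d)+\frac{d^2b^4}3\le\frac{S+10d}2+\frac{d^2b^4}3,
\end{equation*}
where we used $b\ge2000d$. Thus $S\le10d+2d^2b^4/3$, and (\ref{degree}) shows that
\begin{equation*}
E:=d+D\le b^7.
\end{equation*}
This bound is independent of $G$.

\medskip
\textit{Step 3: extrapolating backwards.} Remove all factors of $X$ from $Q$ to obtain $Q_0$. As $M(Q_0)=1$, the constant term of $Q_0$ is $\pm1$ and its roots lie on the unit circle. There is therefore an integer sequence $\tilde k$, defined on all of $\Z$ and annihilated by $Q_0$, with $\tilde k_{G+n}=k_n$ for $n\ge D$. The difference $v=y-\tilde k$ is annihilated by $PQ_0$. This polynomial has at most $E$ roots $\theta_i$, counted with multiplicity, and all have modulus at least $1$. By (\ref{quiet}),
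\begin{equation}
\label{vsmall}
\sum_{2G\le n<G+N}v_n^2\le1/100.
\end{equation}

We now use an auxiliary polynomial of the kind familiar from Tur\'an's power sum method and Hal\'asz's work on it (see \cite[Chapter 5]{Mo}). Put $s=20E$, $\rho=1-1/s$, and
\begin{equation*}
\phi(X)=(1-X)\frac{1-(\rho X)^{s^2}}{1-\rho X}.
\end{equation*}
This is a polynomial of degree $s^2$ with $\phi(0)=1$ and $\phi(1)=0$. On the closed unit disc it satisfies $|\phi|\le\frac2{1+\rho}(1+e^{-s})\le e^{2/s}$. Hence
\begin{equation*}
R(X)=\prod_i\phi(X/\theta_i^{3G})=1+\sum_{j\ge1}r_jX^j
\end{equation*}
has degree at most $400b^{21}$, and $|R|\le e^{1/10}$ on the unit circle. By Parseval's identity, $\sum_{j\ge1}|r_j|^2\le e^{1/5}-1<1/4$.

As $R$ is divisible by $\prod(X-\theta_i^{3G})$, we have $v_n=-\sum_{j\ge1}r_jv_{n+3Gj}$ for every $n$. If $-D\le n\le0$, all the indices on the right lie in $[2G,G+N)$. The Cauchy--Schwarz inequality and (\ref{vsmall}) give
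\begin{equation*}
|y_n-\tilde k_n|\le1/20,\qquad-D\le n\le0.
\end{equation*}
Since $|y_n|\le1/4$ for $n<0$, the integers $\tilde k_{-D},\dots,\tilde k_{-1}$ vanish, and so $\tilde k$ vanishes identically. But then $|y_0|\le1/20$, contradicting $|y_0|\ge1/16$. \qed

\subsection{Proof of Proposition \ref{count}}

We shall see that a rounding is determined by what happens at $O(\EE(x))$ exceptional times. These times may be very far apart, and the difficulty is to specify them economically. Proposition \ref{gap} will let us charge the cost of each one to the time scales that follow it. The next lemma says that these charges do not overlap too much.

\begin{lemma}
\label{charge}
Let $\tau_1<\dots<\tau_r$ be integers, let $\tau_0=-\infty$, and let $\mu$ be a finite measure on $\Z$. Put $I_{ij}=[\tau_i+K^j,\tau_i+K^{j+1})$. Then
\begin{equation*}
\sum_{i=1}^r\ \sum_{\substack{j\ge0\\K^{j+1}\le\tau_i-\tau_{i-1}}}\min(1,\mu(I_{ij}))\le5r+2\mu(\Z).
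\end{equation*}
\end{lemma}

\begin{proof}
At a cost of $2r$, we may restrict to pairs $(i,j)$ with $j\ge1$ and $K^{j+2}\le\tau_i-\tau_{i-1}$. Call such a pair \textit{crowded} if some $\tau_l$ lies in $[\tau_i+K^{j-1},\tau_i+K^{j+1})$.

Suppose that $(i,j)$ is not crowded and $n\in I_{ij}$. The distance from $n$ to the last $\tau_l\le n$ lies strictly between $K^{j-1}$ and $K^{j+1}$, so $n$ determines $j$ up to two possibilities. For fixed $j$, the intervals $I_{ij}$ under consideration are disjoint. These pairs therefore contribute at most $2\mu(\Z)$.

Let $N_j$ be the largest size of a subset of $\{\tau_1,\dots,\tau_r\}$ whose points are at least $K^j$ apart. A subset realising $N_{j+2}$ is obtained by choosing points greedily from left to right, and it contains every $\tau_i$ with $\tau_i-\tau_{i-1}\ge K^{j+2}$. For each crowded pair $(i,j)$, add to it one $\tau_l$ from $[\tau_i+K^{j-1},\tau_i+K^{j+1})$. The points of the enlarged set are at least $K^{j-1}$ apart. Hence there are at most $N_{j-1}-N_{j+2}$ crowded pairs with this $j$. Summing over $j\ge1$ gives at most $3r$.
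\end{proof}

Let $\lambda_1,\dots,\lambda_d$ be the reciprocals of the roots of $P$, and consider the Blaschke product
\begin{equation*}
B(z)=\prod_{i=1}^d\frac{\lambda_i-z}{1-\overline{\lambda_i}z}=\sum_{j\ge0}\beta_jz^j.
\end{equation*}
The $\beta_j$ are real and absolutely summable, and $|\beta_0|=1/M(P)>1/2$. The numerator of $B$ is a constant multiple of $z^dP(1/z)$, so $\sum_j\beta_jx_{n-j}=0$ for all $x\in V(P)$ and all $n$.

For $k=k(x)$ and $n\le0$, put
\begin{equation*}
f_n=\sum_{j\ge0}\beta_jk_{n-j}=\sum_{j\ge0}\beta_j(k_{n-j}-4x_{n-j}).
\end{equation*}
Because $|B|=1$ on the unit circle, we have
\begin{equation}
\label{filter}
\sum_{n\le0}f_n^2\le\sum_{n\le0}\|4x_n\|^2\le16\,\EE(x).
\end{equation}
Call $n\le0$ a \textit{mark} of $k$ if $|f_n|\ge1/4$. Let the marks be $\tau_1<\dots<\tau_r$, and put $\tau_0=-\infty$. By (\ref{filter}),
\begin{equation}
\label{marks}
r\le256\,\EE(x).
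\end{equation}
Once the earlier terms of $k$ are known, different values of $k_n$ give values of $f_n$ more than $1/2$ apart. Thus $k_n$ is determined by $\lfloor2f_n\rfloor$, and it is determined outright if $n$ is known not to be a mark. Moreover $k_n=0$ for $n<\tau_1$, since $k$ has finite support and its first nonzero term occurs at a mark.

For each nonzero $k\in\KK(P)$ we have $\EE_*(k)>0$ by (\ref{marks}), and we fix $x$ with $k(x)=k$ and $\EE(x)\le2\EE_*(k)$. We shall encode $k$ by four positive integers for each mark. The zero sequence receives the empty code.

Suppose that $\tau_{i-1}$ and $(k_n)_{n\le\tau_{i-1}}$ are known. The first integer is
\begin{equation*}
c_i=\lfloor\EE(x;(\tau_{i-1},\tau_i))\rfloor+1.
\end{equation*}
Consider the pairs $(x',T)$, with $x'\in V(P)$ and $T$ an integer in $(\tau_{i-1},1]$, such that $k(x')$ agrees with $k$ up to time $\tau_{i-1}$, has no marks in $(\tau_{i-1},T)$, and
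\begin{equation*}
\EE(x';(\tau_{i-1},T))\le c_i.
\end{equation*}
One such pair is $(x,\tau_i)$. Choose a pair $(x',T)$ with $T$ as large as possible, by a rule depending only on $\tau_{i-1}$, $(k_n)_{n\le\tau_{i-1}}$ and $c_i$. Then $T\ge\tau_i$, and $k(x')$ agrees with $k$ at all $n<\tau_i$.

The second integer is a label in $\{1,2,3,4\}$, and the third is a number $g_i$. They are chosen as follows.
\begin{itemize}
\item If $\tau_i=T$, the label is $1$ and $g_i=1$.
\item If $\tau_i<T$ and $\|x'_{\tau_i}\|>1/16$, the label is $2$. We let $g_i$ be the position of $\tau_i$ among the $n\in(\tau_{i-1},T)$ with $\|x'_n\|>1/16$. Then $g_i\le256c_i$.
\item Otherwise $g_i=\min(\tau_i-\tau_{i-1},T-\tau_i)$, and the label, $3$ or $4$, records which term attains the minimum.
\end{itemize}
These data determine $\tau_i$, and hence $k_n$ for all $n<\tau_i$.

The fourth integer is the position of $\lfloor2f_{\tau_i}\rfloor$ in the list $0,1,-1,2,-2,\dots$. It determines $k_{\tau_i}$, and it is at most $4|f_{\tau_i}|+3\le64f_{\tau_i}^2$. There are no marks after $\tau_r$, so the whole code determines $k$.

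We now estimate $g_i$ when the label is $3$ or $4$. Put $y=x-x'$. The two roundings agree before $\tau_i$, so $|y_n|\le1/4$ for $n<\tau_i$. They differ at $\tau_i$, which is a mark of $k$ but not of $k(x')$. Since $\|4x'_{\tau_i}\|\le1/4$, we get $|4y_{\tau_i}|\ge1-1/2-1/4$, that is, $|y_{\tau_i}|\ge1/16$. Proposition \ref{gap}, applied to a shift of $y$, gives $\EE(y;I_{ij})>1/100$ for all $j\ge0$. As $\|y_n\|^2\le2\|x_n\|^2+2\|x'_n\|^2$, it follows that
\begin{equation*}
1/200\le\min(1,\EE(x;I_{ij}))+\EE(x';I_{ij}).
\end{equation*}
The intervals $I_{ij}$ with $K^{j+1}\le g_i$ are disjoint and lie in $(\tau_i,T)$. Summing over them, we obtain
\begin{equation*}
\Big\lfloor\frac{\log g_i}{\log K}\Big\rfloor\le200c_i+200\sum_{\substack{j\ge0\\K^{j+1}\le g_i}}\min(1,\EE(x;I_{ij})).
\end{equation*}
Recall that $g_i\le\tau_i-\tau_{i-1}$. We may therefore sum over $i$ using Lemma \ref{charge}, with $\mu$ giving mass $\|x_n\|^2$ to each $n\le0$. Together with (\ref{marks}) and $\sum c_i\le r+\EE(x)$, and including the labels $1$ and $2$, this gives
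\begin{equation*}
\sum_{i=1}^r\log g_i\ll\EE(x)\log K,
\end{equation*}
with an absolute implied constant.

By (\ref{filter}) and (\ref{marks}), the other entries of the code have sum $O(\EE(x))$. If the code is $(n_1,\dots,n_{4r})$, we conclude that
\begin{equation*}
\sum_l\log(2n_l^2)\le C_3\,\EE_*(k)\log K
\end{equation*}
for an absolute constant $C_3$. Since $K=(C_1d)^{26}$, we may choose $C_2$ so that $t\ge C_3\log K$. Distinct roundings have distinct codes, and so
\begin{equation*}
\sum_{k\in\KK(P)}e^{-t\EE_*(k)}\le\sum_{s\ge0}\Big(\sum_{n\ge1}\frac1{2n^2}\Big)^s=\frac1{1-\pi^2/12}<6.
\end{equation*}
This proves Proposition \ref{count}, and with it part (i) of Theorem \ref{main}. \qed

\section{The proof for the measure itself}

Erd\H os \cite{Er2} gains smoothness by splitting the random series into residue classes modulo $q$. In higher dimensions a single class need not determine the frequency $\xi$, because distinct eigenvalues may have the same $q$-th power. The following lemma shows that about $\log d$ classes to different moduli always do.

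\begin{lemma}
\label{classes}
Let $q_1,\dots,q_r$ be distinct primes. Suppose that a nonzero sequence $y$ on $\Z$ is annihilated by a polynomial of degree $d$ with nonzero roots, and vanishes on some residue class modulo each $q_i$. Then $d\ge2^r$.
\end{lemma}

\begin{proof}
Write $y_n=\sum_{\theta\in\Theta}\pi_\theta(n)\theta^n$ with nonzero polynomials $\pi_\theta$, so that $1\le|\Theta|\le d$. Exponential polynomials with distinct bases are linearly independent. Hence, for each $i$, every $\theta\in\Theta$ has a partner $\theta'\in\Theta\setminus\{\theta\}$ with $(\theta'/\theta)^{q_i}=1$.

We show by induction on $r$ that a nonempty finite subset of $\C^\times$ with this property has at least $2^r$ elements. The case $r=0$ is trivial. Split the set according to cosets of the group of roots of unity of order dividing $q_1\cdots q_{r-1}$. Each nonempty part has the property for $q_1,\dots,q_{r-1}$. There are at least two such parts, because a partner for $q_r$ lies in a different coset.
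\end{proof}

Let $r=\lfloor\log_2d\rfloor+1$, so that $2^r>d$, and put $Y=C_4w^{-2}r\log(2d)$. If $C_4$ is large enough in terms of $\kappa$, then $8w^2Y/r\ge t$, and Chebyshev's estimates provide $r$ primes $q_1,\dots,q_r$ in $[Y,2Y]$. If the constant $C$ in part (ii) is large enough, we also have $2Yh(A)\le\kappa/20$. The characteristic polynomial $P_i$ of $A^{-q_i}$ then satisfies (\ref{Pcond}).

For $0\le a<q_i$, define $x^{j,i,a}(\xi)\in V(P_i)$ by $x^{j,i,a}(\xi)_n=x^j(\xi)_{q_in-a}$. We have
\begin{equation*}
\sum_{a=0}^{q_i-1}\EE(x^{j,i,a}(\xi))=\EE(x^j(\xi)),
\end{equation*}
so for each $\xi$, $i$ and $j$ one of these terms is at most $\EE(x^j(\xi))/Y$. It now follows from (\ref{fourier}) that
\begin{equation*}
|\widehat\nu(\xi)|\le\sum_{(a_{ij})}\exp\Big(-t\sum_{i=1}^r\sum_{j=1}^m\EE(x^{j,i,a_{ij}}(\xi))\Big),
\end{equation*}
where the outer sum runs over the finitely many choices of $0\le a_{ij}<q_i$.

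Fix one choice, and partition $\R^d$ according to the roundings of the $rm$ sequences $x^{j,i,a_{ij}}(\xi)$. Each cell lies in a translate of
\begin{equation*}
\Omega'=\{\xi\:|\:|x^{j,i,a_{ij}}(\xi)_n|\le1/4\text{ for all $i,j$ and all }n\le0\}.
\end{equation*}
Suppose that all the linear forms defining $\Omega'$ vanish at $\xi$. By the recurrences, the sequences $x^{j,i,a_{ij}}(\xi)$ then vanish identically. Lemma \ref{classes} gives $x^j(\xi)=0$ for every $j$, and irreducibility gives $\xi=0$. Thus $\Omega'$ is bounded.

By Proposition \ref{count}, the corresponding term has integral at most $6^{rm}\operatorname{vol}(\Omega')$. Hence $\widehat\nu\in L^1(\R^d)$, which proves part (ii). \qed

\section{Proof of Proposition \ref{converse}}

Let $\lambda_1,\dots,\lambda_d$ be the roots of $Q$ inside the unit circle. Identify $\R^d$ with $\R[X]/(\prod(X-\lambda_i))$, let $A$ be multiplication by $X$, and take the digits $\pm1$ with equal probabilities. The resulting measure is irreducible. Since the roots of $Q$ have product $\pm1$, we have $h(A)=\log M(Q)$.

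For $n\in\Z$, put $s_n=\sum_i\lambda_i^n$. This tends to $0$ exponentially as $n\to\infty$. The sum of the $n$-th powers of all the roots of $Q$ is an integer, so $\|s_n\|$ also tends to $0$ exponentially as $n\to-\infty$. Each $s_n$ is a real algebraic integer, so it is not an odd multiple of $1/4$. Therefore
\begin{equation*}
\delta=\prod_{n\in\Z}|\cos2\pi s_n|>0.
\end{equation*}
Define $\xi_N\in\R^d$ by $\langle\xi_N,F\rangle=\sum_i\lambda_i^{-N}F(\lambda_i)$. Then
\begin{equation*}
|\widehat\nu(\xi_N)|=\prod_{n\ge-N}|\cos2\pi s_n|\ge\delta.
\end{equation*}
Finally $\xi_N\to\infty$ as $N\to\infty$, because $\langle\xi_N,X^N\rangle=d$ while $X^N\to0$ in $\R^d$. \qed

\begin{thebibliography}{99}

\bibitem{Alg} \textit{Absolute continuity and sharp integrability thresholds for algebraic Bernoulli convolutions outside the Salem case}, preprint, arXiv:2612.39357.

\bibitem{BV1} E. Breuillard, P. P. Varj\'u, \textit{On the dimension of Bernoulli convolutions}, Ann. Probab. 47 (2019).

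\bibitem{BV2} E. Breuillard, P. P. Varj\'u, \textit{Entropy of Bernoulli convolutions and uniform exponential growth of linear groups}, J. Anal. Math. 140 (2020).

\bibitem{BS} A. I. Bufetov, B. Solomyak, \textit{On the modulus of continuity for spectral measures in substitution dynamics}, Adv. Math. 260 (2014).

\bibitem{Do} E. Dobrowolski, \textit{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979).

\bibitem{Er1} P. Erd\H os, \textit{On a family of symmetric Bernoulli convolutions}, Amer. J. Math. 61 (1939).

\bibitem{Er2} P. Erd\H os, \textit{On the smoothness properties of a family of Bernoulli convolutions}, Amer. J. Math. 62 (1940).

\bibitem{HS} K. G. Hare, N. Sidorov, \textit{Multidimensional self-affine sets: non-empty interior and the set of uniqueness}, Studia Math. 229 (2015).

\bibitem{Ka} J.-P. Kahane, \textit{Sur la distribution de certaines s\'eries al\'eatoires}, M\'em. Soc. Math. France 25 (1971).

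\bibitem{KK1} S. Kittle, C. Kogler, \textit{On absolute continuity of inhomogeneous and contracting on average self-similar measures}, arXiv:2409.18936.

\bibitem{KK2} S. Kittle, C. Kogler, \textit{On $L^p$ density of self-similar measures and Bernoulli convolutions}, arXiv:2611.17277.

\bibitem{Le} D. H. Lehmer, \textit{Factorization of certain cyclotomic functions}, Ann. of Math. 34 (1933).

\bibitem{LV} E. Lindenstrauss, P. P. Varj\'u, \textit{Random walks in the group of Euclidean isometries and self-similar measures}, Duke Math. J. 165 (2016).

\bibitem{Mo} H. L. Montgomery, \textit{Ten lectures on the interface between analytic number theory and harmonic analysis}, CBMS 84, Amer. Math. Soc., 1994.

\bibitem{OAI} OpenAI, \textit{Arithmetic classification and non-Pisot singularity for Bernoulli convolutions}, preprint, 2026, github.com/openai/math.

\bibitem{PSS} Y. Peres, W. Schlag, B. Solomyak, \textit{Sixty years of Bernoulli convolutions}, in Fractal Geometry and Stochastics II, Birkh\"auser, 2000.

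\bibitem{Ra} A. Rapaport, \textit{On the Rajchman property for self-similar measures on $\R^d$}, Adv. Math. 403 (2022).

\bibitem{Sa} R. Salem, \textit{Algebraic numbers and Fourier analysis}, Heath, 1963.

\bibitem{Sh} P. Shmerkin, \textit{On the exceptional set for absolute continuity of Bernoulli convolutions}, Geom. Funct. Anal. 24 (2014).

\bibitem{SS} P. Shmerkin, B. Solomyak, \textit{Absolute continuity of complex Bernoulli convolutions}, arXiv:1504.00631.

\bibitem{So1} B. Solomyak, \textit{On the random series $\sum\pm\lambda^n$ (an Erd\H os problem)}, Ann. of Math. 142 (1995).

\bibitem{So2} B. Solomyak, \textit{Fourier decay for homogeneous self-affine measures}, arXiv:2105.08129.

\bibitem{So3} B. Solomyak, \textit{Fourier decay and absolute continuity for typical homogeneous self-similar measures in $\R^d$ for $d\ge3$}, arXiv:2508.14698.

\bibitem{Va} P. P. Varj\'u, \textit{Absolute continuity of Bernoulli convolutions for algebraic parameters}, J. Amer. Math. Soc. 32 (2019).

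\bibitem{VY} P. P. Varj\'u, H. Yu, \textit{Fourier decay of self-similar measures and self-similar sets of uniqueness}, arXiv:2004.09358.

\end{thebibliography}

\end{document}
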